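\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Non-minimal Yang--Mills connections for generic metrics]{Non-minimal Yang--Mills connections on all $\mathrm{SU}(2)$-bundles over a four-manifold with a generic metric}
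\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a generic Riemannian metric on any closed oriented four-manifold, every $\mathrm{SU}(2)$-bundle carries irreducible Yang--Mills connections of arbitrarily large energy which are neither self-dual nor anti-self-dual. No symmetry and no topological hypothesis is needed. The solutions are obtained by gluing instantons of both dualities to an anti-self-dual connection, near points where half of the curvature vanishes to second order. In particular, for generic metrics the Yang--Mills equation is solvable on the bundles which carry no instanton.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected oriented smooth four-manifold, and let $P_k\to M$ be the $\mathrm{SU}(2)$-bundle with second Chern number $k$. A Riemannian metric $g$ splits the curvature of a connection $A$ into its self-dual and anti-self-dual parts $F_A^\pm$, and one has
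\[
E(g,A):=\|F_A^-\|_{L^2}^2+\|F_A^+\|_{L^2}^2,\qquad 8\pi^2k=\|F_A^-\|_{L^2}^2-\|F_A^+\|_{L^2}^2 .
\]
The critical points of the energy $E(g,\cdot)$ are the Yang--Mills connections. Those with $F_A^+=0$ or $F_A^-=0$ are the instantons, and the others are called \emph{non-minimal}.

It is a basic question whether every $P_k$ carries a Yang--Mills connection. C. Taubes \cite{T82}, \cite{T84} proved that instantons exist when $|k|$ is large. For the remaining bundles they may fail to exist. Their moduli space has negative expected dimension when $0<8k<3(1-b_1+b^+)$, and there is none with $k=1$ over a flat torus \cite{BvB}. Direct minimization does not fill this gap, since the limit of a minimizing sequence may live on another bundle \cite{Sed}. The parallel question for harmonic maps has a negative answer: by a theorem of J. Eells and J. Wood \cite{EW}, there is no harmonic map of degree one from a two-torus to a two-sphere, whatever the metrics.

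Irreducible non-minimal solutions have been constructed in the presence of symmetry. Over the round sphere they were found by L. Sibner, R. Sibner and K. Uhlenbeck \cite{SSU} for $k=0$, and by L. Sadun and J. Segert \cite{SS} for $k\neq\pm1$; see also \cite{Bor}. H.-Y. Wang \cite{Wang} treated the standard $S^2\times S^2$ and $S^1\times S^3$, while T. Parker \cite{Parker} and U. Gritsch \cite{Gritsch} treated certain manifolds with invariant metrics. In this article we deal with all four-manifolds and all bundles.

\begin{theorem}[Theorem \ref{main}]
Let $k\in\mathbb Z$ and $E_0>0$. For an open and dense set of metrics on $M$, in the $C^\infty$ topology, the bundle $P_k$ carries an irreducible, nondegenerate, non-minimal Yang--Mills connection of energy greater than $E_0$.
\end{theorem}

\begin{corollary}[Corollary \ref{residual}]
For a residual set of metrics on $M$, every $\mathrm{SU}(2)$-bundle over $M$ carries infinitely many gauge equivalence classes of irreducible non-minimal Yang--Mills connections, with unbounded energy.
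\end{corollary}

This answers the existence question for generic metrics, and shows that the Eells--Wood obstruction has no counterpart for any $M$ and $k$. We do not obtain the result for every metric, and we make no claim about any particular one.

The natural way to lower the Chern number of an anti-self-dual connection is to attach small self-dual bubbles to it. Such a bubble interacts with the anti-self-dual curvature at its center, as Taubes observed in \cite{Tpath}, and this obstructs the gluing. Necessary balancing conditions were found by H. Yin \cite{Yin}, M. Gauvrit \cite{Gauvrit}, and A. Waldron and H. Yin \cite{WY}. There is one equation for each parameter of each bubble, and one for each deformation of the background. This leads to a circular count. Many bubbles are needed to cancel the forces on the background, while a background of large charge seems needed to cancel the forces on many bubbles.

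The first step is to break this circle. We prescribe one finite jet of the curvature, which makes it very small along a short geodesic arc. A small change of the metric then produces \emph{any} number of second order zeros of the curvature on the arc, and the charge stays the same. The next step is to show that bubbles placed at these zeros can be balanced. They can even be balanced so that the self-dual curvature of the resulting solution has the same special jet at another point. We then repeat the construction with the opposite orientation, which raises the Chern number to the required value. Finally, the way in which the stress tensor depends on the centers and scales of the bubbles shows that the solutions can be made nondegenerate.

The analysis is a Lyapunov--Schmidt reduction in the tradition of \cite{T82}, \cite{T84}. A reduction of this kind for the second order equation was carried out by T. Isobe and A. Marini \cite{IM} for a boundary value problem. The use of the far fields of small instantons to prescribe the curvature locally goes back to \cite{T84} and to S. Donaldson \cite{Don}.

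Section 2 contains the deformation theory that we need. In Section 3 we construct the zeros of the curvature and the balanced weights. Sections 4 and 5 contain the analysis, which is combined into a gluing theorem in Section 6. In Section 7 we count Chern numbers and prove the results stated above.

\section{Yang--Mills connections and their deformations}

\subsection{Conventions}
We identify $\mathfrak{su}(2)$ with $\operatorname{Im}\Hq=\R^3$, with standard basis $e_1,e_2,e_3$. An element of $\Lambda^\pm\otimes\ad P$ is thus a $3\times3$ matrix. The Yang--Mills equation is equivalent to each of the equations $d_AF_A^+=0$ and $d_AF_A^-=0$.

A \emph{pair} $(g,A)$ consists of a smooth metric and a Yang--Mills connection whose curvature components span the fiber of $\ad P$ at some point. The last condition is open, and it implies that $A$ is irreducible. We write $K$ for the finite-dimensional space of solutions $v$ of the linearized Yang--Mills equation with $d_A^*v=0$. The pair is \emph{nondegenerate} if $K=0$. In that case it persists under all small changes of the metric.

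The letter $\Gamma$ denotes a finite-dimensional affine space of smooth symmetric tensors through $g$. We write $\cM_\Gamma$ for the set of gauge equivalence classes of pairs near $(g,A)$ with metric in $\Gamma$, and $\pr:\cM_\Gamma\to\Gamma$ for the projection.

\subsection{Anti-self-dual pairs}
An \emph{ASD pair} is a pair with $F_A^+=0$ for which $d_A^+$ is onto. For such a pair $K=\ker d_A^+\cap\ker d_A^*$ has the dimension given by the index theorem, and $\cM_\Gamma$ is a manifold of dimension $\dim\Gamma+\dim K$. We use two standard results.

\begin{theorem}\label{taubes}
\emph{(a)} For a dense set of smooth metrics on $M$, some $P_k$ carries an irreducible anti-self-dual connection $A$ with $d_A^+$ onto.

\emph{(b)} Let $g$ be such a metric and $y\in M$. Let $I_t$ be a smooth family of finite energy anti-self-dual connections on $\R^4$, parametrized by a closed ball. For small $\sigma>0$ there is a continuous family $A_{t,\sigma}$ of irreducible anti-self-dual connections on a bundle over $(M,g)$, with $d^+$ onto, which has the following property. In normal coordinates at $y$ dilated by $1/\sigma$, and in trivializations depending continuously on $t$, one has $A_{t,\sigma}\to I_t$ in $C^\infty_{\mathrm{loc}}(\R^4)$ as $\sigma\to0$, uniformly in $t$.
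\end{theorem}

Part (a) combines \cite{T84} with the generic metrics argument of \cite[Chapter 3]{FU}. That argument applies because Taubes' solutions are close to the standard instanton near their concentration points, and so are not locally reducible. Part (b) is the unobstructed gluing theorem; see \cite[\S7.2, \S8.2]{DK}, and \cite{Feehan}, \cite{FL} for metrics which are not conformally flat near $y$.

\subsection{The stress tensor}
The \emph{stress tensor} $T\in\Omega^0(\Lambda^+\otimes\Lambda^-)$ of a pair is obtained from $F_A^+\otimes F_A^-$ by contracting the Lie algebra indices. Identify $\Lambda^+\otimes\Lambda^-$ with the trace-free symmetric tensors. Then the derivative of $E$ in the direction of a variation $h$ of the metric is a fixed nonzero multiple of $\int\la T,h\ra$. Let $\delta_vT$ be the derivative of $T$ in the direction $v\in K$, and consider the map
\begin{equation}\label{control}
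h\longmapsto\Big(v\mapsto\int_M\la\delta_vT,h\ra\Big)\in K^* .
\end{equation}
We call the pair \emph{regular} if this map is onto. We call $\Gamma$ \emph{transverse} if the map is onto on the directions of $\Gamma$. For regular pairs we only use transverse $\Gamma$, and we fix a subspace $Z$ of its directions which \eqref{control} maps isomorphically to $K^*$.

By the implicit function theorem in a Coulomb slice, $\cM_\Gamma$ is then a manifold of dimension $\dim\Gamma$, with $\ker d\pr=K$. Moreover $(\pr,T)$ is an immersion. In the same way, the nearby solutions with arbitrary $C^{\ell,1/2}$ metrics, $\ell\ge3$, form a Banach manifold $\cM$ on which $\pr$ is Fredholm of index zero. It is a graph over the product of $K$ with a complement of $Z$, so smooth pairs are dense in it.

\begin{definition}\label{curved}
A regular pair is \emph{curved} if there is no path $\zeta(s)$ in $\cM_\Gamma$, passing through it at $s=0$, such that
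\[
\zeta'(0)\ne0,\qquad(\pr\circ\zeta)'(0)=(\pr\circ\zeta)''(0)=0,\qquad(T\circ\zeta)''(0)=0 .
\]
\end{definition}

The condition does not depend on $\Gamma$. Indeed, if $\Gamma\subset\Gamma'$ then $\cM_\Gamma=\pr^{-1}(\Gamma)$ is cut out transversely in $\cM_{\Gamma'}$, so such a path in $\cM_{\Gamma'}$ agrees to second order with a path in $\cM_\Gamma$. For the immersion $\Xi=(\pr,T)$, the condition says that
\begin{equation}\label{nolines}
d^2\Xi(v,v)\notin\operatorname{im}d\Xi\qquad\text{for all unit vectors }v\in\ker d\pr .
\end{equation}
Hence it is open.

\begin{proposition}\label{nondeg}
Every curved pair is a limit of nondegenerate pairs.
\end{proposition}

\begin{proof}
In a small neighborhood in $\cM$, choose a smooth pair at which $d=\dim K$ is minimal. It is curved, and $\pr$ has constant corank $d$ near it. Locally, therefore, $\pr$ is a submersion with connected $d$-dimensional fibers onto a submanifold $\mathcal N$ of codimension $d$.

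On $\cM$ the differential of $E$ is a fixed multiple of $\int\la T,d\pr\ra$. So $E$ descends to $\mathcal N$, and along the fiber over $g$ the pairing of $T$ with $T_g\mathcal N$ is constant. Thus $T$ maps the fiber into an affine space of dimension at most $d$. As $T$ is an immersion on the fiber, it is a local diffeomorphism onto that space. If $d>0$, the preimage of a line segment contradicts Definition \ref{curved}.
\end{proof}

\section{Zeros of the curvature}

\subsection{The local model}
Write $\R^4=\R\times\R^3$, with first coordinate $t$. An anti-self-dual form $dt\wedge u-*_3u$ is closed if and only if
\begin{equation}\label{maxwell}
\operatorname{div}u=0,\qquad\partial_tu=-\operatorname{curl}u .
\end{equation}
Let $\cP_n$ be the space of closed anti-self-dual $\R^3$-valued forms whose coefficients are homogeneous polynomials of degree $n$. The space $\cP_1$ is the tensor product of $\R^3$ with an irreducible $\mathrm{SO}(4)$-module of dimension $8$. Let $\psi_2\in\cP_2$ be the form whose three components correspond to the gradients $u$ of the harmonic functions
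\[
x_1^3-3x_1x_2^2,\qquad x_2^3-3x_2x_1^2,\qquad x_1x_2x_3 .
\]
It vanishes to second order along the $t$-axis, and it has rank three at a generic point.

Fix an integer $N\ge3$. Given a metric, a connection, and frames of $TM$ and $\ad P$ at a point $y$, define for $\psi\in\Omega^-(\ad P)$
\[
\Psi\psi=\Big(\psi,\ \Pi_1\nabla\psi,\ \Pi_2\nabla^2\psi,\ \big(\nabla_t^{\,n-1}\Pi_1\nabla\psi\big)_{3\le n\le N}\Big)(y)\ \in\ Y:=\cP_0\oplus\cP_1\oplus\cP_2\oplus\cP_1^{\,N-2}.
\]
Here $\Pi_n$ is the orthogonal projection to $\cP_n$, and $\nabla_t$ is the derivative along the geodesic tangent to the first frame vector. Put $w=(0,0,\psi_2,0,\dots,0)$. A frame of the opposite orientation defines the same map $\Psi^+$ on self-dual forms. When the metric varies, frames are kept orthonormal by the Gram--Schmidt process.

\begin{definition}
A point $y$ is an \emph{axial point} of $F_A^-$ if $\Psi F_A^-$ is a nonzero multiple of $w$ for some frames at $y$. Axial points of $F_A^+$ are defined using $\Psi^+$.
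\end{definition}

For a Yang--Mills connection, $\nabla F_A^-$ takes values in $\cP_1$. Hence at an axial point the leading Taylor term of $F_A^-$ is a nonzero multiple of $\psi_2$, and
\begin{equation}\label{axial}
|F_A^-|+|\nabla F_A^-|=O(t^N)\quad\text{along the geodesic.}
\end{equation}

Let $R_x:\Lambda^\pm\to\Lambda^\mp$ be induced by the reflection in $x^\perp$. The entries of $|x|^2R_x$ are harmonic quadratic polynomials. Given $\beta\in C_c^\infty(\R^4;\Lambda^+\otimes\R^3)$, there is a unique closed $L^2$ form $\varphi_\beta$ with self-dual part $\beta$. The Fourier transform of its anti-self-dual part is $-R_\xi\hat\beta$. So, off the support of $\beta$, we have $\varphi_\beta=G*\beta$, where $G(x)$ is a nonzero multiple of $|x|^{-4}R_x$.

\begin{lemma}\label{flat}
For the flat metric and the trivial connection, the following hold.
\begin{enumerate}
\item The component of $\Psi$ of order $n$ maps $\cP_n$ onto its target.
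\item The vectors $\Psi(G(\cdot-x)q)$, with $x\neq0$ and $q\in\Lambda^+\otimes\R^3$, span $Y$.
\item Let $x_1,\dots,x_m$ be distinct points outside a closed ball $\Omega$. Then the $1$-jets of $\varphi_\beta$ at these points take all values in $(\cP_0\oplus\cP_1)^m$, as $\beta$ ranges over the forms supported in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for $n\le2$. In \eqref{maxwell}, the field $u|_{t=0}$ is an arbitrary divergence-free polynomial, and the component of order $n\geq3$ is $\pm\operatorname{curl}^{n-1}u|_{t=0}$. The curl maps the divergence-free fields of degree $n+1$ onto those of degree $n$.

(2) If $da\in\cP_n$ and $\chi$ is a cut-off function equal to $1$ near $0$, then $d(\chi a)=\varphi_\beta$ with $\beta$ supported away from $0$. Now apply (1).

(3) Suppose that $(\eta_j,\eta_j')_j$ annihilates all these jets. Then
\[
\sum_j\la\eta_j,G(x_j-x)q\ra+\la\eta_j',\nabla G(x_j-x)q\ra=0
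\]
for all $q$ and all $x\in\Omega$. By analyticity this holds for all $x$ other than the $x_j$. The pole of order five at $x_j$ shows that $\eta_j'$ annihilates every $\nabla G(x)q$. These span $\cP_1$ by irreducibility, so $\eta_j'=0$. The pole of order four then gives $\eta_j=0$.
\end{proof}

\subsection{Choosing weights}
For $p\in\Hq$, let $q(p)\in\R^3\otimes\R^3$ be the matrix of $\xi\mapsto p\xi\bar p$. These matrices span $\R^3\otimes\R^3$, and $q(p)+\sum_aq(pe_a)=0$. So finitely many of them generate $\R^3\otimes\R^3$ as a convex cone.

\begin{lemma}\label{weights}
Let $W$ be a vector space of dimension $D$, and let $\mathrm{ev}_j:W\to\R^3\otimes\R^3$, $1\le j\le m$, be linear maps. Suppose that there are $2D$ disjoint sets of indices $I$, for each of which $(\mathrm{ev}_j)_{j\in I}$ is injective. Then for every $\theta\in W^*$ there are nonzero $p_1,\dots,p_m\in\Hq$ such that the functionals $\la\mathrm{ev}_j,q(p_j)\ra$ span $W^*$ and have sum $\theta$. In particular, their sum is a submersion at $p$ as a function of $p$.
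\end{lemma}

\begin{proof}
Each set $I$ provides a finite collection of functionals $\la\mathrm{ev}_j,q(p)\ra$, $j\in I$, which generates $W^*$ as a cone. Take one functional from each of the first $D$ collections so as to form a basis. Let $\theta'$ be $\theta$ minus their sum.

For the other $D$ collections we use the argument of B\'ar\'any's colorful Carath\'eodory theorem \cite{Barany}. Choose one functional from each, so that the cone they generate is as close as possible to $\theta'$. Let $\theta''$ be its point closest to $\theta'$. If $\theta''\ne\theta'$, then $\theta''$ is a nonnegative combination of at most $D-1$ of the generators. Replace an unused generator by a member of its collection having positive inner product with $\theta'-\theta''$. This decreases the distance, a contradiction. So $\theta''=\theta'$.

We have obtained the sum $\theta$ with some of the $p_j$ equal to zero. Give these small nonzero values, and restore the sum by rescaling the members of the basis.
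\end{proof}

\subsection{An instanton with an axial point}

\begin{proposition}\label{start}
For every $N$, a dense set of metrics occurs in an ASD pair whose curvature has an axial point.
\end{proposition}

\begin{proof}
We use the ADHM construction in the form of \cite[Chapter II]{Atiyah}. Let $x_1,\dots,x_m\in\Hq\setminus0$ be distinct, and let $p$ be a row of nonzero quaternions. For small $s$, the implicit function theorem gives a symmetric quaternionic matrix $B=\operatorname{diag}(x_j)+O(s^2)$ such that $B^*B+s^2p^*p$ is real. Indeed, the linear part of the $(i,j)$ equation is $B_{ij}\mapsto\operatorname{Im}((\bar x_i-\bar x_j)B_{ij})$, which is onto. The rank condition holds because the $p_j$ are nonzero. The resulting instanton is
\[
\frac{\operatorname{Im}(u^*du)}{1+|u|^2},\qquad u=s\big(p(B-x)^{-1}\big)^*,
\]
and we orient $\Hq$ so that it is anti-self-dual. Near $0$, its curvature divided by $s^2$ converges to a fixed nonzero multiple of $\sum_jG(x-x_j)q(p_j)$, smoothly in $(x,p)$.

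By Lemma \ref{flat}(2), and since spanning is an open condition, we may choose the $x_j$ so that Lemma \ref{weights} applies to $W=Y^*$ and $\theta=w$. Fixing a small $s$, we get a family of instantons $I_t$, with $t$ in a small ball about $0\in Y$, such that $\Psi F_{I_t}=c\,w+t$ at the origin. Here $c\neq0$ is a constant.

Now apply Theorem \ref{taubes}. Computed in the dilated metric, $t\mapsto\Psi F_{A_{t,\sigma}}$ is continuous and converges uniformly to $c\,w+t$. By Brouwer's theorem it takes the value $c\,w$ when $\sigma$ is small. The corresponding curvature has rank three somewhere, because $\psi_2$ does.
\end{proof}

\subsection{Splitting an axial point into double zeros}

\begin{definition}
Let $(g,A)$ be an ASD pair or a regular pair. Distinct points $y_1,\dots,y_m$ are \emph{transverse double zeros} of $F_A^-$ if, for some $\Gamma$, the map
\[
J:\cM_\Gamma\to(\cP_0\oplus\cP_1)^m,\qquad J=\big(F^-(y_j),\nabla F^-(y_j)\big)_j,
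\]
computed in a Coulomb slice, vanishes at $(g,A)$ and is a submersion there.
\end{definition}

The point of the next statement is that $N$ does not depend on $m$.

\begin{proposition}\label{split}
Let $\ell\ge3$ and $N=\ell+13$. Let $(g,A)$ be an ASD pair, or a regular pair, such that $F_A^-$ has an axial point $y$. Then for every $m$ there are pairs of the same kind, arbitrarily $C^{\ell,1/2}$-close to $(g,A)$, which have $m$ transverse double zeros.
\end{proposition}

\begin{proof}
The implicit function theorem assigns to each small $h\in C^{3,1/2}$ a solution $(g+h+z(h),A(h))$, smoothly in $h$. Here $A(h)-A$ is in Coulomb gauge and orthogonal to $K$. In the regular case $z(h)\in Z$, and in the ASD case $z(h)=0$.

Use normal coordinates at $y$ and a radial gauge, and put $r=|x|$ and $\psi=F_A^-$. Let $x_j=(j,0,0,0)$, and choose a closed ball $\Omega\subset\R^4$ on which $\psi_2$ has rank three. A trace-free symmetric tensor $H$ acts as a map $\Lambda^-\to\Lambda^+$, and every $\beta$ supported in $\Omega$ has the form $H\psi_2$. By Lemma \ref{flat}(3), there is a space $\mathcal H$ of such tensors for which
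\begin{equation}\label{iso}
H\longmapsto\big(\text{$1$-jet of $\varphi_{H\psi_2}$ at $x_j$}\big)_j
\end{equation}
is an isomorphism onto $(\cP_0\oplus\cP_1)^m$. For small $\rho>0$, put $y_j=\rho x_j$ and $h=H(x/\rho)$. Let $J_\rho(H)$ be the value of $J$ at the solution associated with $h$.

We first estimate $dJ_\rho(0)$. Let $|H|=1$, and let $\dot z,a,\varphi$ be the derivatives of $z,A,F^-$ in the direction $h$. Then $|\dot z|\le C\|h\|_{L^1}\le C\rho^4$. The form $a$ is the image of $h$ under a pseudodifferential operator of order $-1$, and $\varphi$ is its image under one of order $0$. Hence
\[
|a|\le C\rho^4(r+\rho)^{-3},\qquad\|\varphi\|_{H^{-3}}\le C\rho^4 .
\]
Also $|\nabla^ia|\le C\rho^{1-i}$ on balls of radius comparable to $\rho$ about the $y_j$. Differentiating the equation $d_AF^-=0$ and the anti-self-duality of $F^-$ gives
\[
d_A\varphi=-[a\wedge\psi],\qquad\varphi^+=(h+\dot z)\psi,
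\]
with a suitable normalization of the action of tensors on forms. Since $|\psi|\le Cr^2$, both right-hand sides are $O(\rho^4)$ in $L^2$. The operator $d_A$ has injective symbol on $\Lambda^-$, so $\|\varphi\|_{L^2}\le C\rho^4$.

The forms with coefficients $\rho^{-2}\varphi(\rho x)$ are therefore bounded in $L^2$. Any weak limit is closed, lies in $L^2(\R^4)$, and has self-dual part $cH\psi_2$, where $c\psi_2$ is the leading term of $\psi$. So the limit is $c\,\varphi_{H\psi_2}$, and by elliptic estimates the convergence is smooth near the $x_j$. By \eqref{axial}, $dJ_\rho(0)H$ is the collection of $1$-jets of $\varphi$ at the $y_j$, up to $O(\rho^N)$. Since \eqref{iso} is invertible, we obtain the first of the estimates
\[
\|dJ_\rho(0)^{-1}\|\le C\rho^{-2},\qquad|J_\rho(0)|\le C\rho^N,\qquad\|d^2J_\rho(H)\|\le C\rho^{-8}\ \text{ for }|H|\le\rho^5 .
\]
The second is \eqref{axial}, and the third follows from $\|h\|_{C^4}\le C\rho^{-4}|H|$. The constants depend on $m$, but the exponents do not.

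As $N>12$, Newton's method gives a zero $H=O(\rho^{N-2})$ of $J_\rho$, at which $dJ_\rho$ is invertible. The corresponding $h$ is $O(\rho^{N-3-\ell})$ in $C^{\ell+1}$. Take for $\Gamma$ the affine space whose directions are spanned by the tensors $h$, together with $Z$ in the regular case.
\end{proof}

\subsection{The double zeros detect all deformations}\label{detect}
Let $(g,A)$ be an ASD pair with transverse double zeros $y_1,\dots,y_m$. Choose another point $x_*$, and frames there defining $\Psi^+$. Each $\eta\in Y^*$ gives a distribution $\eta\circ\Psi^+$ supported at $x_*$. Consider the space of distributional solutions
\[
W=\big\{(v,\eta):\ d_A^+v=\eta\circ\Psi^+,\ d_A^*v=0\big\}.
\]
Since $d_A^+$ is onto, there is an exact sequence $0\to K\to W\to Y^*\to0$. So $D=\dim W$ depends only on the bundle and on $N$. Put $\mathrm{ev}_j(v,\eta)=d_Av(y_j)\in\Lambda^-\otimes\ad P$.

\begin{proposition}\label{separate}
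Suppose we are given disjoint sets of indices $I$, each with $D+1$ elements. Then there are ASD pairs arbitrarily $C^\infty$-close to $(g,A)$, with the same transverse double zeros, for which $\mathrm{ev}_I=(\mathrm{ev}_j)_{j\in I}$ is injective on $W$ for each $I$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of ASD pairs in a small neighborhood of $(g,A)$ which have double zeros at the $y_j$. These zeros are automatically transverse. Choose a member of $\mathcal S$ which maximizes the sum of the ranks of the $\mathrm{ev}_I$. Each rank is then constant on $\mathcal S$ near this member. Approximate $\Gamma$ by an affine space of real analytic tensors. By transversality the latter still meets $\mathcal S$ nearby, so we may assume that $g$ is analytic. Then $A$ is analytic in suitable gauges, and so are the elements of $W$ away from $x_*$. In particular $F_A$ has rank three on a dense open set. Let $(v,\eta)\in\ker\mathrm{ev}_I$.

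\emph{Step 1: dual fields.} Let $(q_j)_{j\in I}$ annihilate the image of $\mathrm{ev}_I$. The functional $b\mapsto\sum_j\la q_j,d_A^-b(y_j)\ra$ vanishes on $K$. It also vanishes on the image of $d_A$, because $F_A(y_j)=0$. So there is a unique self-dual distribution $Q$ with
\begin{equation}\label{Q}
\int_M\la Q,d_A^+b\ra=\sum_{j\in I}\la q_j,d_A^-b(y_j)\ra\qquad\text{for all }b .
\end{equation}
It is smooth and $d_A$-closed away from the $y_j$. Thus \eqref{Q} remains true for $b$ singular at $x_*$, and applying it to $W$ gives $\Psi^+Q=0$. The leading singularity of $Q$ at $y_j$ is the flat one, namely a fixed nonzero multiple of $|x|^{-4}R_xq_j$.

Since $|I|>D$, some summand $j\in I$ meets the image of $\mathrm{ev}_I$ only in zero. For this index, $q_j$ can be prescribed arbitrarily. Hence there is a ball $\Omega$ near $y_j$, missing all the marked points, on which $F_A$ has rank three and the fields $Q$ span $\Lambda^+\otimes\ad P$ pointwise.

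\emph{Step 2: $v$ is an infinitesimal gauge transformation on $\Omega$.} Let $b$ be supported in $\Omega$, and put $A_s=A+sb$. On $\Omega$ the components of $F_{A_s}$ span a three-plane in $\Lambda^2$ on which the wedge product is negative definite. Following Urbantke \cite{Urb}, let $g_s$ be the metric which has this plane as $\Lambda^-$ and has the volume form of $g$. Then $(g_s,A_s)$ is an ASD pair which equals $(g,A)$ outside $\Omega$, so it lies in $\mathcal S$.

As the rank is constant, $(v,\eta)$ extends to a smooth path $(v_s,\eta_s)$ in $\ker\mathrm{ev}_I$. On $\Omega$ we can write $d_{A_s}v_s=S_sF_{A_s}$, with $S_s\in\operatorname{End}(\ad P)$. Differentiating at $s=0$, with $S=S_0$, we find
\[
d_A^+\dot v=\big(S\,d_Ab-[v\wedge b]\big)^++\dot\eta\circ\Psi^+,\qquad d_A\dot v(y_j)=0\quad(j\in I).
\]
Insert $\dot v$ in \eqref{Q} and integrate by parts, using $d_AQ=0$ on $\Omega$. This gives
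\[
\int_\Omega\big\la Q,\ (d_AS+\ad v)\wedge b\big\ra=0
\]
for all $b$ and all $Q$. Therefore $d_AS+\ad v=0$ on $\Omega$. Write the skew-symmetric part of $S$ as $-\ad\xi$. The skew-symmetric part of the equation then says that $v=d_A\xi$.

\emph{Step 3: conclusion.} A solution of $d_A\xi=v$ is the same as a parallel section $(\xi,1)$ of an analytic connection on $\ad P\oplus\R$. It therefore continues along every path in $M\setminus x_*$. The continuation is single-valued, since $\ad P$ has no nonzero local parallel sections. Like $v$, it has polynomial growth at $x_*$, so it extends to a distribution on $M$. Then $v'=v-d_A\xi$ is supported at $x_*$, and $d_A^+v'=\eta\circ\Psi^+$. Choose the extension so that $v'=0$ if possible, and otherwise so that the order $n$ of $v'$ is minimal.

Suppose that $v'\ne0$, and let $\sigma(\zeta)$ be its principal symbol. If $(\zeta\wedge\sigma)^+=0$, then $\zeta\wedge\sigma=0$, since a real decomposable anti-self-dual form is zero. In that case $\sigma$ is a polynomial multiple of $\zeta$, and the order could be lowered. So $d_A^+v'$ has order exactly $n+1$, with symbol $(\zeta\wedge\sigma)^+$. This symbol annihilates all closed self-dual forms of degree $n+1$. By Lemma \ref{flat}(1), no $\eta\circ\Psi^+$ has such a principal symbol. Hence $v'=0$ and $\eta=0$. Finally, $v=d_A\xi$ and $d_A^*v=0$ give $v=0$.
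\end{proof}

\section{Approximate solutions by gluing}

\subsection{The model bubble}
Identify $\R^4$ with $\Hq$. Put $r=|x|$, $\gamma=x/r$ and $\vartheta=\gamma^{-1}d\gamma=\sum\vartheta_ae_a$. The form $\omega=d(r^2\vartheta)=\sum\omega_ae_a$ has constant coefficients, and
\[
\omega_1=2r^2\Big(\frac{dr}r\wedge\vartheta_1-\vartheta_2\wedge\vartheta_3\Big),\quad\text{and cyclically.}
\]
We choose the identification so that $\omega$ is anti-self-dual. The $\omega_a$ identify $\Lambda^-$ with $\R^3$, and then $q(p)=p\,\omega\,\bar p$. The standard self-dual instanton of scale $\mu$, in singular gauge, is
\[
\alpha_\mu=(1-f)\vartheta,\qquad f=\frac{r^2}{r^2+\mu^2},\qquad F_{\alpha_\mu}=\frac{\mu^2}{(r^2+\mu^2)^2}R_x\omega .
\]
Consider the solutions of $d_{\alpha_\mu}^-b=d_{\alpha_\mu}^*b=0$ with $b\in L^4$ and $\nabla b\in L^2$. They form the eight-dimensional tangent space to the moduli space of framed instantons of charge one \cite{DK}. They are the forms $\iota_XF_{\alpha_\mu}$, where $X$ lies in the span of the four translations, the dilation, and the three rotations generated by the $\omega_a$. We multiply the translations by $\mu$, so that all eight forms have norms independent of $\mu$.

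\begin{lemma}\label{model}
Let $\phi$ be a closed anti-self-dual $\R^3$-valued form with affine coefficients.
\begin{enumerate}
\item For every $L>0$ we have $\int_{r=L}\la\phi\wedge r^{-2}\vartheta\ra=-\frac{\pi^2}2\la\phi(0),\omega\ra$.
\item For $X$ as above, $\int_{\R^4}\la\phi,[\alpha_\mu\wedge\iota_XF_{\alpha_\mu}]\ra=\frac{\pi^2}2\mu^2\la(\mathrm{Lie}_X\phi)(0),\omega\ra$.
\item If $\phi=\sum\Phi_{ab}\,\omega_ae_b$, with $\Phi$ constant, symmetric and trace-free, then $d_{\alpha_\mu}(f\phi)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Stokes' theorem the integral is $L^{-4}\int_{r\le L}\la\phi\wedge\omega\ra$.

(2) Put $b=\iota_XF_{\alpha_\mu}$. Since $d_{\alpha_\mu}^-b=0$, the integrand is $\la\phi\wedge db\ra=d\la\phi\wedge b\ra$. At infinity $b=\mu^2\iota_Xd(r^{-2}\vartheta)+O(r^{-5})$. The leading term differs from $\mu^2\mathrm{Lie}_X(r^{-2}\vartheta)$ by an exact form. The form $\la\phi\wedge r^{-2}\vartheta\ra$ is closed, since $d(r^{-2}\vartheta)=r^{-4}R_x\omega$ is self-dual. So its Lie derivative has zero flux, and the integral equals $-\mu^2\int_{r=L}\la\mathrm{Lie}_X\phi\wedge r^{-2}\vartheta\ra$. Now apply (1).

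(3) Let $\nu=\vartheta_1\wedge\vartheta_2\wedge\vartheta_3$ and $\nu_1=\frac{dr}r\wedge\vartheta_2\wedge\vartheta_3$, and cyclically. For any constant $\Phi$ one computes
\begin{align*}
d_{\alpha_\mu}(f\phi)&=f(1-f)\Big(2\frac{dr}r\wedge\phi+[\vartheta\wedge\phi]\Big)\\
&=-4r^2f(1-f)\Big(\sum_{a,b}(\Phi_{ab}-\Phi_{ba}+\delta_{ab}\tr\Phi)\nu_ae_b+\sum_{a,b,c}\epsilon_{abc}\Phi_{ab}\,\nu e_c\Big).\qedhere
\end{align*}
\end{proof}

\subsection{The gluing data}\label{data}
Fix an ASD pair or a regular pair $u_0\in\cM_\Gamma$, distinct points $y_1,\dots,y_m$ with frames, and $p^0\in(\Hq\setminus0)^m$. Our parameters are
\[
u=(g_u,A_u)\in\cM_\Gamma,\qquad p\in\Hq^m,\qquad c\in(\R^4)^m,\qquad z\in Z,
\]
in a small fixed neighborhood of $(u_0,p^0,0,0)$. In the ASD case we take $Z=0$. The metric is $g=g_u+z$, and we write $A=A_u$. For small $\mu>0$, the $j$-th bubble has center $\exp_{y_j}(\mu c_j)$, scale $\mu_j=\mu|p_j|$ and gluing angle $p_j/|p_j|$.

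We pull back by diffeomorphisms and bundle automorphisms depending smoothly on the parameters. We may then assume that fixed coordinates on fixed disjoint balls $B_j$ are $g$-normal coordinates about the centers. We may also assume that a fixed trivialization over $B_j$ is the radial gauge of $A$ defined by the frame rotated by $p_j/|p_j|$. Thus $g=\delta+O(r^2)$ and $|A|\le Cr$ on $B_j$, where $r$ is the distance to the nearest center. Let $\chi_j$ be a fixed cut-off function on $B_j$, equal to $1$ near the center. Put
\[
\hat A=A+\alpha,\qquad\alpha=\sum_j\chi_j\alpha_{\mu_j}.
\]
After the gauge transformation $\gamma$ near each center, $\hat A$ is a Lipschitz connection on a bundle $\hat P$ with $c_2(\hat P)=c_2(P)-m$.

Let $H=W^{1,2}(\Lambda^1\otimes\ad P)$, with a fixed norm $\|\cdot\|$. We have $|\alpha|\le C/r$ and Hardy's inequality $\|b/r\|_{L^2}\le C\|b\|$. By Kato's inequality the latter holds for every connection. Hence $H$ is also the space of $W^{1,2}$ forms for $(\hat P,\hat A)$, and the two norms are equivalent uniformly in $\mu$. All constants below are independent of $\mu$ and of the parameters.

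Put $\eps=\mu^{1.9}$. Write $F_{\hat A}^-=F_A^-+e$. The error $e$ comes from $[A\wedge\alpha]$, from the deviation of the metric, and from the cut-off, so $|e|\le C\mu^2(r+\mu)^{-2}$. For the forms $b_{j,X}=\chi_j\,\iota_XF_{\alpha_{\mu_j}}$ the same three sources give $|d_{\hat A}^-b_{j,X}|+|d_{\hat A}^*b_{j,X}|\le C\mu^2(r+\mu)^{-2}$. Also $|b_{j,X}|\le C\mu^2(r+\mu)^{-3}$. Since $\mu^2|\log\mu|^{1/2}\le\eps$, we obtain in $L^2$ norms
\begin{equation}\label{est}
\begin{gathered}
\|e\|_2+\|r\alpha\|_2+\|rb_{j,X}\|_2+\|d_{\hat A}^-b_{j,X}\|_2+\|d_{\hat A}^*b_{j,X}\|_2\le C\eps,\\
\|\alpha\|_2+\|rF_{\alpha_{\mu_j}}\|_2\le C\mu .
\end{gathered}
\end{equation}

\subsection{The equation}
For $a\in H$ put $A'=\hat A+a$, and define $\cG(a)\in H^*$ by
\[
\cG(a)(b)=\int_M\la F_{A'}^-,d_{A'}b\ra+\la d_{\hat A}^*a,d_{A'}^*b\ra .
\]
This is a cubic polynomial in $a$. By the Sobolev and Hardy inequalities, its coefficients and all their derivatives in the parameters are bounded uniformly in $\mu$. By \eqref{est},
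\begin{equation}\label{error}
\cG(0)(b)=\int_M\la F_A^-,d_Ab\ra+O(\eps\|b\|),\qquad\text{so}\qquad\|\cG(0)\|\le C(|z|+\eps).
\end{equation}

Suppose that $\cG(a)=0$, with $\mu$ and $\|a\|$ small. This is an elliptic system, and the usual regularity argument for small critical nonlinearities gives $a\in W^{1,s}$ for all $s<\infty$. Away from the centers $a$ is smooth, and it tends to zero in $C^\infty_{\mathrm{loc}}$ with $\mu$, $z$ and $\|a\|$. Testing with $b=d_{A'}\xi$ kills the first term of $\cG$, and shows that $d_{\hat A}^*a$ is parallel. The curvature of $A'$ is close to that of $A$ away from the centers, so it spans $\ad\hat P$ somewhere. Hence $d_{\hat A}^*a=0$. Thus $A'$ is a Yang--Mills connection, and after a gauge transformation $(g,A')$ is a pair.

We shall use the following consequence of the interpolation inequalities.
\begin{quote}
$(*)$ Suppose that a function of the parameters is $O(\mu^\delta)$ with $\delta>0$, and that each of its derivatives is $O(\mu^{-3})$. Then it tends to zero together with all its derivatives.
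\end{quote}

\section{Correcting the approximate solution}

\subsection{The linearized operator}
The derivative of $\cG$ at $a=0$ is the symmetric form
\[
\cL(a,b)=\int_M\la d_{\hat A}^-a,d_{\hat A}^-b\ra+\la F_{\hat A}^-,[a\wedge b]\ra+\la d_{\hat A}^*a,d_{\hat A}^*b\ra .
\]
In the ASD case, let $K$ now denote the space $K_u$ attached to $u$. In the regular case, let it be the fixed space attached to $u_0$. Let $\cV\subset H$ be spanned by $K$ and the $8m$ forms $b_{j,X}$, and let $H'$ be its orthogonal complement. These summands of $\cV$ become mutually orthogonal as $\mu\to0$. From \eqref{est} and Hardy's inequality,
\begin{equation}\label{approxker}
\|\cL(\cdot,b_{j,X})\|\le C\eps,\qquad\|\cL(\cdot,v)\|\le C(\mu+\kappa)\|v\|\quad(v\in K),
\end{equation}
where $\kappa$ is the size of the parameter neighborhood.

\begin{lemma}\label{invert}
For small $\mu$ and $\kappa$, the form $\cL$ defines an isomorphism $H'\to(H')^*$ with uniformly bounded inverse.
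\end{lemma}

\begin{proof}
Otherwise, along a sequence with $\mu,\kappa\to0$, there are unit vectors $a_n\in H'$ with $\cL(a_n,\cdot)\to0$ on $H'$. By \eqref{approxker}, the same holds on all of $H$.

A weak limit of the $a_n$ solves the gauge-fixed linearized equation at $u_0$ away from the centers. Points have zero capacity, so it does so on $M$. It is orthogonal to $K$, so it vanishes. Next dilate by $1/\mu_j$ about a center. A weak limit there satisfies $d_{\alpha_1}^-a=d_{\alpha_1}^*a=0$, and it is orthogonal to all eight solutions. So it vanishes too.

By Rellich's theorem, $a_n\to0$ in $L^2(M)$, and the dilated forms tend to zero in $L^2_{\mathrm{loc}}(\R^4)$. They are bounded in $L^4$, and $F_{\alpha_1}\in L^2$. Hence $\int(1+|F_{\hat A}|)|a_n|^2\to0$. Now $\cL(a_n,a_n)\to0$ gives $d_{\hat A}^-a_n\to0$ and $d_{\hat A}^*a_n\to0$ in $L^2$. The Weitzenb\"ock inequality
\[
\|\nabla_{\hat A}a\|_2^2\le2\|d_{\hat A}^-a\|_2^2+\|d_{\hat A}^*a\|_2^2+C\int_M(1+|F_{\hat A}|)|a|^2
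\]
then gives $\|a_n\|\to0$, a contradiction.
\end{proof}

\subsection{The contraction mapping argument}

\begin{lemma}\label{LS}
For small $\mu$ and each $(u,p,c)$, there are unique small $a\in H'$ and $z\in Z$ such that $\cG(a)$ vanishes on $H'$ in the ASD case, and on $H'\oplus K$ in the regular case. They satisfy $\|a\|+|z|\le C\eps$, and all their derivatives in $(u,p,c)$ are bounded uniformly in $\mu$.
\end{lemma}

\begin{proof}
In the ASD case, the linearization is uniformly invertible by Lemma \ref{invert}. In the regular case it is a map $H'\oplus Z\to(H')^*\oplus K^*$ with bounded blocks. The block $H'\to K^*$ is small by \eqref{approxker}. By \eqref{error} and $(*)$, the block $Z\to K^*$ is close to a fixed nonzero multiple of the isomorphism \eqref{control}. So the linearization is again uniformly invertible. The initial error is $O(\eps)$, and all higher derivatives are uniformly bounded. The contraction mapping principle gives the result.
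\end{proof}

\subsection{The remaining equations}
From now on $a$ and $z$ are those of Lemma \ref{LS}. Let $\phi_j$ be the first order Taylor polynomial, at the $j$-th center, of the anti-self-dual curvature of the pair $u$. It is a closed anti-self-dual form on $\R^4$.

\begin{lemma}\label{forces}
We have
\begin{equation}\label{f1}
\cG(a)(b_{j,X})=\frac{\pi^2}2\mu_j^2\la(\mathrm{Lie}_X\phi_j)(0),\omega\ra+O(\mu^{3.8}).
\end{equation}
In the ASD case, let $v$ be a smooth form such that $d_A^*v=0$ and $d_A^+v$ vanishes on the $B_j$. Let $v_j$ be the value of $d_Av$ at the $j$-th center. Then
\begin{equation}\label{f2}
\cG(a)(v)=\int_M\la F_{A'}^+,d_A^+v\ra-\frac{\pi^2}2\sum_j\mu_j^2\la v_j,\omega\ra+O(\mu^{2.9}\|v\|_{C^2}).
\end{equation}
\end{lemma}

\begin{proof}
Put $b=b_{j,X}$. By \eqref{approxker} and \eqref{est},
\[
\cG(a)(b)=\cG(0)(b)+O(\eps^2)=\int\la F_A^-,d_Ab\ra+\int\la F_A^-,[\alpha\wedge b]\ra+O(\eps^2).
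\]
The first integral is $O(|z|\,\|b\|_{L^1})=O(\eps^2)$. In the second, replace $F_A^-$ by $\phi_j$ and $g$ by the flat metric. The cost is at most $C\int(r^2+|z|)|\alpha||b|=O(\eps^2)$. Removing the cut-off and integrating over $\R^4$ costs $O(\mu^4)$. Lemma \ref{model}(2) now gives \eqref{f1}.

For \eqref{f2}, note that $\|d_{A'}^*v\|_2\le C\mu$, so the gauge-fixing term is $O(\eps\mu)$. By the Bianchi identity, the other term equals
\[
\int\la F_{A'}^+,d_{A'}v\ra=\int\la F_{A'}^+,d_A^+v\ra+\int\la F_{A'}^+,[(\alpha+a)\wedge v]\ra .
\]
In $L^2$ we have $F_{A'}^+=\sum\chi_jF_{\alpha_{\mu_j}}+O(\eps)$. By \eqref{est} and Hardy's inequality, the last integral is therefore
\[
\sum_j\int_{\R^4}\la F_{\alpha_{\mu_j}},[\alpha_{\mu_j}\wedge\tilde v_j]\ra+O(\eps\mu),
\]
where $\tilde v_j$ is the first order Taylor polynomial of $v$. The form $d\tilde v_j=v_j$ is anti-self-dual, so the integrand is $d\la F_{\alpha_{\mu_j}}\wedge\tilde v_j\ra$. Its flux at infinity is
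\[
\mu_j^2\int_{r=L}\la d(r^{-2}\vartheta)\wedge\tilde v_j\ra=\mu_j^2\int_{r=L}\la v_j\wedge r^{-2}\vartheta\ra ,
\]
and Lemma \ref{model}(1) applies.
\end{proof}

Let $\Phi_j=\Phi_j(u,p)$ be the matrix of $F^-_{A_u}(y_j)$ in the basis $\omega_a\otimes p_je_bp_j^{-1}$. Let $\nabla\Phi_j$ be the matrix of its covariant derivative in the same basis. Define
\[
\cO_j=\big(\tr\Phi_j,\ \Phi_j-\Phi_j^{\mathsf T},\ \tr\nabla\Phi_j\big)\in\R^8 .
\]
In the ASD case, define also
\[
\cO_0\in K_u^*,\qquad\cO_0(v)=\sum_j\la d_{A_u}v(y_j),q(p_j)\ra .
\]
Let $\cO(u,p)$ be the collection of these quantities.

The three parts of $\cO_j$ arise in \eqref{f1} from the dilation, the rotations and the translations. Divide \eqref{f1} by $\mu_j^2$ in the first two cases and by $\mu_j^3$ in the third. Divide \eqref{f2}, for $v\in K_u$, by $\mu^2$. By $(*)$, and up to nonzero constant factors,
\begin{equation}\label{limit}
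\text{the remaining components of $\cG(a)$, so normalized, converge to $\cO$ in $C^\infty$.}
\end{equation}

\subsection{The curvature inside a bubble}

\begin{lemma}\label{core}
Suppose that $\cG(a)=0$. Then for every $L$, with $f$ taken at the scale $\mu_j$,
\[
\|F_{A'}^--f\phi_j(0)\|_{L^2(B_j\cap\{r\le L\mu\})}\le C_L\,\mu^{2.2}.
\]
\end{lemma}

\begin{proof}
By \eqref{f1}, $\phi_j(0)=\phi+O(\mu^{1.8})$, where $\phi$ is constant with a symmetric trace-free matrix. Let $\tilde\phi$ be the anti-self-dual part of $\phi$ for the metric $g$. By Lemma \ref{model}(3), $|d_{A'}(f\tilde\phi)|\le C(r+|a|)$.

Put $\rho=\mu^{2/3}$. Let $\chi$ be a cut-off function equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$, and put $\psi=\chi(F_{A'}^--f\tilde\phi)$. We have $d_{A'}F_{A'}^-=0$ and $\|F_{A'}^--F_A^-\|_2\le C\eps$. On the support of $d\chi$ we have $|F_A^--f\tilde\phi|\le C\rho$. Therefore
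\[
\|d_{A'}\psi\|_2\le C\rho^{-1}(\eps+\rho^3)+C(\rho^3+\eps)\le C\mu^{1.2}.
\]
The Weitzenb\"ock formula on anti-self-dual forms involves only the Riemann tensor and $F_{A'}^-$. Both are small in $L^2$ on $\{r\le2\rho\}$, so these terms are absorbed using the Sobolev inequality. Hence $\|\psi/r\|_2\le C\|\nabla_{A'}\psi\|_2\le C\mu^{1.2}$, which gives the claim.
\end{proof}

\section{The gluing theorem}

\begin{definition}
The data $(u_0,p^0)$ are \emph{balanced} if the following hold.
\begin{enumerate}
\item The map $\cO$ vanishes at $(u_0,p^0)$ and is a submersion there.
\item Each matrix $\Phi_j(u_0,p^0)$ is invertible.
\item Either $u_0$ is a curved pair, or $u_0$ is an ASD pair and the $m$ summands of $\cO_0$ span $K^*$.
\end{enumerate}
\end{definition}

Let $\cZ_0$ be the manifold of parameters $(u,p,c)$ near $(u_0,p^0,0)$ with $\cO(u,p)=0$. In the ASD case, take $x_*$ and $W=W_u$ as in \S\ref{detect}, with $x_*$ outside the closures of the $B_j$. Put
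\[
\Theta(u,p)=\sum_j\la\mathrm{ev}_j,q(p_j)\ra\in W_u^* .
\]
The restriction of $\Theta$ to $K_u$ is $\cO_0$. So on $\cZ_0$ we may regard $\Theta$ as an element of $(W_u/K_u)^*=Y$.

\begin{theorem}\label{glue}
Suppose that the data are balanced. After shrinking $\cZ_0$, for all small $\mu$ there is a family of curved pairs $(g_\mu,A_\mu)$ on $\hat P$, parametrized by $\cZ_0$. As $\mu\to0$ one has, uniformly on $\cZ_0$,
\[
g_\mu\to g_u\ \text{ in }C^\infty,\qquad\|F_{A_\mu}^-\|_2\to\|F_{A_u}^-\|_2 .
\]
In the ASD case, $\mu^{-2}\Psi^+F_{A_\mu}^+$ is continuous on $\cZ_0$ and converges uniformly to $\frac{\pi^2}2\Theta$.
\end{theorem}

\begin{proof}
\emph{Existence.} By \eqref{limit} and condition (1), the parameters with $\cG(a)=0$ form a manifold $\cZ_\mu$ which converges smoothly to $\cZ_0$. We identify the two. Each point gives a pair $(g_\mu,A_\mu)=(g_u+z,A')$, and the first two limits follow from Lemma \ref{LS}. In both cases, counting parameters and equations gives $\dim\cZ_\mu=\dim\Gamma$.

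\emph{The self-dual curvature.} In the ASD case, let $\beta$ be a self-dual form supported near $x_*$. Let $v_\beta\perp K_u$ solve $d_A^+v_\beta=\beta$ and $d_A^*v_\beta=0$. By \eqref{f2},
\[
\mu^{-2}\int\la F_{A'}^+,\beta\ra\longrightarrow\frac{\pi^2}2\sum_j\la d_Av_\beta(y_j),q(p_j)\ra ,
\]
uniformly for $\|\beta\|_{C^3}\le1$. Near $x_*$ the connections $A'$ converge smoothly, and $F_{A'}^+$ solves the overdetermined elliptic equation $d_{A'}F_{A'}^+=0$. Hence $\mu^{-2}F_{A'}^+$ converges smoothly there. Letting $\beta$ tend to $\eta\circ\Psi^+$ identifies the image of the limit under $\Psi^+$ as $\frac{\pi^2}2\Theta$. Continuity follows from the continuity of $a$ in $H$ and interior estimates.

\emph{Regularity.} By construction, $\cG$ is a submersion to $H^*$ as a function of $(u,p,c,z,a)$. Let $v$ belong to the space $K$ of the new pair, and suppose that $\delta_vT$ annihilates the directions of $\Gamma$. We claim that $\cG(a)(v)$ has zero derivative in all the variables.

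Variations of the connection contribute nothing, because $v$ solves the linearized equation. Variations of the metric in $\Gamma$ contribute nothing by assumption, and those induced by diffeomorphisms contribute nothing by invariance. The gauge-fixing term contributes nothing, because both its factors vanish. So $v=0$. Thus the new pair is regular and $\Gamma$ is transverse for it. We obtain a smooth map from $\cZ_\mu$ to the manifold $\cM_\Gamma$ of the new pair, and the two have the same dimension.

\emph{The stress tensor.} Let $h$ be a compactly supported smooth tensor on $\R^4$. In $g_\mu$-normal coordinates at $y_j$, consider
\[
\mu^{-2}\int\la T,h(x/\mu)\ra .
\]
On the support of the integrand, $F_{A'}^+=F_{\alpha_{\mu_j}}+O(\eps)$ in $L^2$. By Lemma \ref{core}, this quantity is a fixed nonzero multiple of $\int\la\tau_j,h\ra$, up to $O(\mu^{0.2})$, where
\[
\tau_j=\frac{|p_j|^2}{\Delta_j^3}\,|x-c_j|^2R_{x-c_j}\Phi_j,\qquad\Delta_j=|x-c_j|^2+|p_j|^2 .
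\]
When tested against tensors supported away from the $y_j$, the tensor $T$ converges to the stress tensor $T_u$ of $u$, with error $O(\mu^{1/2})$. By $(*)$, both convergences hold in $C^2(\cZ_0)$. Consider the limit map
\[
\Xi_0=(g_u,\ T_u,\ \tau_1,\dots,\tau_m)\quad\text{on }\cZ_0 .
\]
We show below that $\Xi_0$ is an immersion which satisfies \eqref{nolines} at the base point. By compactness, finitely many test tensors then suffice, and both properties persist for small $\mu$. The approximating maps depend only on the metric and the stress tensor of the new pair. Hence $\cZ_\mu\to\cM_\Gamma$ is a local diffeomorphism, and the new pairs are curved.

Take a path in $\cZ_0$ through the base point, with $\dot g_u=0$. Suppose that either $\dot\Xi_0=0$ or $\ddot\Xi_0=0$. We must show that its velocity vanishes.

Put $U_j=|p_j|^2|x-c_j|^2R_{x-c_j}\Phi_j$. As rational functions of $x$,
\[
\dot\tau_j=-3\dot\Delta_jU_j\Delta_j^{-4}+(\text{polynomial})\Delta_j^{-3},\qquad
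\ddot\tau_j=12\dot\Delta_j^2U_j\Delta_j^{-5}+(\text{polynomial})\Delta_j^{-4}.
\]
The quadratic polynomial $\Delta_j$ is irreducible. It does not divide $U_j$, which is nonzero and homogeneous in $x-c_j$. The polynomial $\dot\Delta_j$ has degree at most one. So in both cases $\dot\Delta_j=0$, that is, $c_j$ and $|p_j|$ have zero derivative.

Since $\dot g_u=0$, we have $\dot u=v\in K$. If $u_0$ is curved, then $v=0$. This follows from regularity if $\dot\Xi_0=0$, and from Definition \ref{curved} if $\ddot\Xi_0=0$. If $u_0$ is an ASD pair, differentiate $\tr\Phi_j=0$. The rotation of $p_j$ does not contribute, because $\Phi_j$ is symmetric. So $\la d_Av(y_j),q(p_j)\ra=0$ for every $j$, and $v=0$ by condition (3).

It follows that $\dot\Phi_j=\Phi_j\theta_j$, where the skew-symmetric matrix $\theta_j$ is the velocity of the gluing angle. As $\Phi_j$ stays symmetric, $\Phi_j\theta_j+\theta_j\Phi_j=0$. The sum of two eigenvalues of $\Phi_j$ is minus the third, which is nonzero by condition (2). Hence $\theta_j=0$.
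\end{proof}

\section{Chern numbers}

Theorem \ref{glue} lowers the Chern number by the number of bubbles. Applied with the opposite orientation, it raises the Chern number by the number of bubbles. We use it once in each direction.

\begin{theorem}\label{main}
Let $k\in\mathbb Z$ and $E_0>0$. For an open and dense set of metrics on $M$, in the $C^\infty$ topology, the bundle $P_k$ carries an irreducible, nondegenerate, non-minimal Yang--Mills connection of energy greater than $E_0$.
\end{theorem}

\begin{proof}
Openness follows from the implicit function theorem. For density, fix $\ell\ge3$ and a nonempty $C^\ell$-open set $\mathcal U$ of smooth metrics. Put $N=\ell+13$. All perturbations below are taken so small that the metric stays in $\mathcal U$.

\emph{Step 1.} By Proposition \ref{start}, there is an ASD pair on some $P_{k_0}$, with metric in $\mathcal U$, whose curvature has an axial point. This fixes $D=\dim W$. Choose $m$ so that
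\[
m\ge2D(D+1),\qquad8\pi^2m>E_0+1,\qquad n:=k-k_0+m\ge1 .
\]
By Propositions \ref{split} and \ref{separate}, we may assume that the pair has $m$ transverse double zeros, and that the maps $\mathrm{ev}_j$ satisfy the hypothesis of Lemma \ref{weights}.

\emph{Step 2.} Let $\theta\in W^*$ be given by $\theta(v,\eta)=\eta(w)$. Lemma \ref{weights} provides $p$ such that $\Theta=\theta$ and the summands of $\Theta$ span $W^*$. At this point the map
\[
(u,p)\longmapsto\big((\Phi_j,\nabla\Phi_j)_j,\ \Theta-\theta\big)
\]
vanishes. Its derivative is block triangular. The first component is onto in $u$, by transversality, and has zero derivative in $p$. The second is onto in $p$. So the map is a submersion.

We may therefore pass to a nearby point $(u_0,p^0)$ at which $\Theta=\theta$, each $\nabla\Phi_j$ is zero, and each $\Phi_j$ is a small nonzero multiple of $\operatorname{diag}(1,1,-2)$. These data are balanced. Moreover $\Theta:\cZ_0\to Y$ is a submersion, with value $w$ at the base point. By Theorem \ref{glue} and Brouwer's theorem, for small $\mu$ some member of the glued family satisfies $\Psi^+F^+=\frac{\pi^2}2\mu^2w$.

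We have obtained a curved pair on $P_{k_0-m}$ for which $F^+$ has an axial point. Its $\|F^-\|_2^2$ is close to $8\pi^2k_0$, so $\|F^+\|_2^2$ is close to $8\pi^2m$.

\emph{Step 3.} Apply Proposition \ref{split} with the opposite orientation. It gives a nearby pair, still curved, for which $F^+$ has $n$ transverse double zeros. Take all $p_j=1$. By transversality we may again move in $\cM_\Gamma$ until each $\nabla\Phi_j$ is zero and each $\Phi_j$ is a small nonzero multiple of $\operatorname{diag}(1,1,-2)$. The data are then balanced.

Theorem \ref{glue}, with the opposite orientation, gives a curved pair on the bundle with Chern number
\[
k_0-m+n=k .
\]
For this pair $\|F^+\|_2^2$ is close to $8\pi^2m$, and $\|F^-\|_2^2$ is close to $8\pi^2(k_0+n)$. So it is non-minimal and has energy greater than $E_0$. Both conditions are open, and Proposition \ref{nondeg} gives a nondegenerate pair with the same properties.
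\end{proof}

\begin{corollary}\label{residual}
For a residual set of metrics on $M$, every $\mathrm{SU}(2)$-bundle over $M$ carries infinitely many gauge equivalence classes of irreducible non-minimal Yang--Mills connections, with unbounded energy.
\end{corollary}

\begin{proof}
Intersect the open dense sets of Theorem \ref{main} over all $k\in\mathbb Z$ and all positive integers $E_0$.
\end{proof}

\end{document}
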